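# Estimates for solutions of Burgers type equations in several space variables and Gelfand's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the large time asymptotics of solutions of $u_t+\operatorname{div}F(u)=\Delta u$ in $\mathbb R^{1+n}$ with step-like initial data. The flux is arbitrary, and the perturbation of the step may be large and need not decay along it. The solution converges uniformly to the one-dimensional wave pattern, with each shock front displaced by a bounded function. For a nondegenerate flux every displacement follows an explicit linear law, which at sonic shocks is in general a fractional diffusion of order $3/2$. The proofs rest on a weighted a priori estimate that is uniform in time.

**Résumé.** Nous résolvons le problème de Gelfand pour les équations de type Burgers à plusieurs variables d'espace, avec un flux quelconque et des perturbations grandes et non localisées. Pour un flux non dégénéré, chaque front de choc obéit asymptotiquement à une équation linéaire explicite.

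*MSC:* 35K55, 35L65, 35B40, 35B53

*Keywords:* Burgers type equations, Gelfand's problem, wave-trains, sonic shocks, Liouville theorem

## 1. Introduction

We consider the equation
$$u_t+f(u)_x+\operatorname{div}_y g(u)=\Delta u,\qquad x\in\mathbb R,\ y\in\mathbb R^n,\ n\ge1,\tag{1.1}$$
where $F=(f,g)$ is any $C^\infty$ flux and $\nabla,\Delta$ act in $(x,y)$. Solutions independent of $y$ are called planar. For them the following question goes back to Gelfand [5], and it is Problem I of Henkin, Shananin and Tumanov [9].

**Problem.** Describe, as $t\to\infty$, the solution of (1.1) whose initial value satisfies
$$|u(0,x,y)-H(x)|\le\psi(x),\qquad \psi\in L^1(\mathbb R)\cap L^\infty(\mathbb R),\tag{1.2}$$
where $H$ is the Heaviside function.

Any two distinct limit states reduce to $0,1$ by an affine change of $u$.

On the line the answer is a sequence of wave-trains and rarefactions. See [12], [21], [19], [4], [9], [8], and [13] for recent work. In several variables, a single non-sonic shock is stable under small localized perturbations [6], [7], [10]. Large perturbations have been treated for weak shocks [20] and in cylinders of bounded cross-section [16], [3], [14]; see also [15]. Some patterns without shocks are studied in [11]. Here we solve the problem in the whole space, for every flux.

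Let $f^c$ be the largest convex minorant of $f$ on $[0,1]$. Put $P=f-f^c$ on $[0,1]$ and $P=0$ elsewhere. Let $(\alpha_j,\beta_j)$ be the components of $\{P>0\}$; there may be infinitely many. Define $C_j\in\mathbb R$, $B_j\in\mathbb R^n$ and $U_j$ by
$$(C_j,B_j)=\frac{F(\beta_j)-F(\alpha_j)}{\beta_j-\alpha_j},\qquad U_j'=P(U_j),\qquad U_j(0)=\frac{\alpha_j+\beta_j}2 .$$
Then $U_j(x-C_jt)$ is a wave-train solution of (1.1). Let $V(t,x)$ be the planar solution with initial value $H$. It satisfies $V_x>0$ for $t>0$, and we define $X_j(t)$ by $V(t,X_j(t))=U_j(0)$.

**Definition.** An end $p$ of $(\alpha_j,\beta_j)$ is *sonic* if $f'(p)=C_j$. The flux is *nondegenerate* if the $C_j$ are distinct and $f''>0$ at all zeros of $P$ in $[0,1]$, except perhaps at non-sonic ends. The *shock profile condition* holds if $(\alpha_1,\beta_1)=(0,1)$.

Only $0$ and $1$ can be non-sonic ends. A nondegenerate flux has finitely many shocks. For such a flux put $\nu_p=g'(p)-B_j$ at each sonic end $p$ of $(\alpha_j,\beta_j)$. Let $g_j(v)$ be the projection of $g(v)-g(\alpha_j)-B_j(v-\alpha_j)$ onto the orthogonal complement of these vectors. Define $K_t^j$ by $\int e^{-i\eta\cdot y}K^j_t\,dy=e^{-t\Lambda_j(\eta)}$, where
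$$\Lambda_j(\eta)=iB_j\cdot\eta+|\eta|^2+\frac1{\beta_j-\alpha_j}\Big[\int_{\alpha_j}^{\beta_j}\frac{(g_j\cdot\eta)^2}{P^2}\,dv-\sum_{p\ \rm sonic}\frac{2\,(i\nu_p\cdot\eta)^{3/2}}{f''(p)}\Big].\tag{1.3}$$
The power is the principal one. Thus $K^j_t$ is a probability density: a Gaussian convolved with at most two one-dimensional $3/2$-stable laws.

**Theorem 1.** *Let $u$ solve (1.1), (1.2). All limits are taken as $t\to\infty$.*

i) *For every flux there are functions $h_j(t,y)$, each bounded and with $\sup_y|\nabla_yh_j|\to0$, such that*
$$\sup_{x,y}\Big|u-V-\sum_j\big[U_j(x-X_j(t)+h_j(t,y))-U_j(x-X_j(t))\big]\Big|\to0.\tag{1.4}$$
*Moreover $u_x-P(u)\to0$ and $\nabla_yu\to0$ uniformly.*

ii) *If the flux is nondegenerate, there are $m_j\in L^\infty(\mathbb R^n)$ such that*
$$\sup_y|h_j(t,y)-(K_t^j*m_j)(y)|\to0 .$$

iii) *If in addition the shock profile condition holds, then*
$$\sup_{x,y}\big|u-U_1\big(x-X_1(t)+(K^1_t*m)(y)\big)\big|\to0,\qquad m(y)=\int_{\mathbb R}(u(0,x,y)-H(x))\,dx .$$

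**Remarks.**

1. The functions $V$ and $X_j$ depend only on $f$ and belong to the one-dimensional theory. The hypotheses of iii) correspond to those of [9, Theorem 1 i)]. According to that theorem $X_1(t)=C_1t-\gamma_0\ln t-d_0+o(1)$, where $\gamma_0=1/f''(1)-1/f''(0)$ with the terms of non-sonic ends omitted. For several waves see [8]. We do not use these results.

2. Without sonic ends, (1.3) is the symbol of a heat equation with drift. This law of motion is known for small localized perturbations of one shock [6], [7], [10]. An analogue for bistable fronts is in [18].

3. Every shock accompanied by another wave has a sonic end. For example, let $n=1$, $f=(u-\frac12)^3$, $g=u^2$. A shock from $0$ to $\frac34$ is followed by a rarefaction, and $\Lambda_1=\frac34i\eta+\eta^2-\frac2{\sqrt3}(i\eta)^{3/2}$. If $u(0)=H(x+m(y))$ with $m$ bounded and $m(\pm\infty)=m_\pm$, then $h_1(T,\pm\infty)=m_\pm$ for large $T$, and Proposition 1 below allows us to take $m_1=m$. So a step in the front persists and spreads like $t^{2/3}$, not $t^{1/2}$.

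4. We obtain no rates of convergence and no general formula for $m_j$ when several waves are present. The difference-differential Problem II of [9] is not treated.

Theorem 1 is deduced from the following estimate and the Liouville theorem that it yields. Neither requires nondegeneracy.

**Theorem 2.**

i) *Let $u,V$ be any bounded solutions of (1.1) on $[t_1-1,t_2]$, with $V$ planar, $V_x>0$ and $\int\sup_y|u-V|\,dx\le M_1$. Let $L>0$ and $0<\varepsilon\le1/L$. Let $\varrho>0$ be smooth for $t_1\le t\le t_2$, with $\int\varrho\,dy\le1$ and $|\nabla\varrho|\le\varepsilon\varrho$. Put*
$$\mathcal R=\varrho_t+F'(V)\cdot\nabla\varrho+\Delta\varrho,\qquad w=(u(t,x-L,y)-V)_++(V-u(t,x+L,y))_+ .$$
*Then*
$$\Big|\Big[\iint\varrho\,(u-V)\,dx\,dy\Big]_{t_1}^{t_2}\Big|\le A\varepsilon LM_1+A\int_{t_1}^{t_2}\!\!\iint\big(|\mathcal R|(LV_x+w)+|\nabla\varrho|w^2\big),\tag{1.5}$$
*where $A$ depends only on a bound for $F''$ on the range of the solutions.*

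ii) *A solution of (1.1) that is defined for all $t\in\mathbb R$ and lies between two translates of $U_j(x-C_jt)$ is itself such a translate.*

**Remarks.**

1. If $\mathcal R=0$ and $w=0$, then (1.5) says that averages of a large solution follow the linearized equation, with an error independent of $t_2-t_1$. The proof superposes Kruzhkov's entropies relative to translates of $V$; compare the adapted entropies of [1].

2. The closest results to ii) that we know are the Liouville theorems of [16] in cylinders and of [2] for bistable fronts.

Section 2 derives Theorem 1 from Theorem 2, which is proved in Section 3. Two facts about the linearized equation are proved in the Appendix.

## 2. Asymptotics for solutions with step-like initial data

We use freely the maximum principle, $L^1$ contraction, Kato's inequality and interior parabolic estimates. In particular, all derivatives of a bounded solution are bounded for $t\ge1$. The letters $A,c$ denote positive constants.

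Put $M=\|\psi\|_1$. Let $\overline V,\underline V$ be the planar solutions with initial values $H\pm\psi$. Both $u$ and $V$ lie between them, and $\|\overline V-V\|_1=\|V-\underline V\|_1=M$.

**Lemma 1.** *For every flux, $P(V)\le V_x\le P(V)+2t^{-1/2}$.*

**Proof.** We compare in the phase plane, a classical device (cf. [19]). By approximation we may replace $H$ by $(1+\tanh(x/\tau))/2$ with small $\tau$. For smooth $\Pi(t,v)$, the function $q=V_x-\Pi(t,V)$ satisfies
$$q_t+f'(V)q_x-q_{xx}=(\Pi-f)_{vv}V_x^2-\Pi_t.\tag{2.1}$$
Take $\Pi=f-l$, where $l$ is the chord over $(\alpha_j,\beta_j)$. The right side vanishes, and $q\ge0$ on the parabolic boundary of $\{\alpha_j<V<\beta_j\}$. This gives the lower bound.

By (2.1) we also have $V_x\le\Pi(t,V)$ whenever, on $0\le v\le1$,
$$\Pi>0,\qquad\lim_{t\to0}\min_v\Pi=\infty,\qquad(\Pi-f)_{vv}\le0,\qquad\Pi^2(\Pi-f)_{vv}\le\Pi_t .\tag{2.2}$$
These conditions hold for $\Pi=f-l+t^{-1/2}(1+v(1-v))$, where $l$ is any affine minorant of $f$ on $[0,1]$. Now minimize over $l$. ∎

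**Proof of Theorem 1 i).** Take any points $(t_k,x_k,y_k)$ with $t_k\to\infty$ and move them to the origin. Along a subsequence, $u,V,\overline V,\underline V$ converge locally with all derivatives to solutions $u_\infty,V_\infty,\overline V_\infty,\underline V_\infty$ defined for all $t$. Lemma 1 gives $\partial_xV_\infty=P(V_\infty)$ at every time. By forward uniqueness, $V_\infty$ is either a constant or a translate of some $U_j(x-C_jt)$.

Suppose that $V_\infty$ is constant. The energy identity and Nash's inequality give $\|\overline V_\infty(t)-V_\infty\|_2\le AM(t-s)^{-1/4}$ for all $s<t$. Hence $\overline V_\infty=V_\infty$. The same holds for $\underline V_\infty$, so $u_\infty=V_\infty$.

Suppose that $V_\infty$ is the $j$-th wave-train, and let $L>M/(\beta_j-\alpha_j)$. The function $z=\overline V-V(t,x+L)$ is integrable and solves $z_t+(bz)_x=z_{xx}$ with bounded $b$. We use the dissipation of its $L^1$ norm, as in [4]. If the limit $z_\infty$ took both signs at some time, the evolutions of the positive and negative parts of $z$ would overlap by a fixed amount one time unit later, by the lower bound for the fundamental solution. The nonincreasing norm $\|z\|_1$ would then drop by a fixed amount infinitely often, which is impossible. Since $\int z_\infty\,dx\le M-L(\beta_j-\alpha_j)<0$, we get $z_\infty\le0$. Arguing likewise for $\underline V$,
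$$V_\infty(t,x-L)\le\underline V_\infty\le u_\infty\le\overline V_\infty\le V_\infty(t,x+L).\tag{2.3}$$
By Theorem 2 ii), $u_\infty=V_\infty(t,x+h)$ for a constant $h$ with $|h|\le L$.

In both cases $\nabla u_\infty=(P(u_\infty),0)$. This proves the last assertion of i).

Consequently, for large $t$ we have $u_x>0$ wherever $u=U_j(0)$. There is then exactly one $h_j(t,y)$ with $u(t,X_j-h_j,y)=U_j(0)$; for earlier times put $h_j=0$. Taking $x_k=X_j(t_k)$ above shows that $h_j$ is bounded, that $\nabla_yh_j=\nabla_yu/u_x\to0$ uniformly, and that for every $R$
$$\sup_{|x-X_j|\le R,\ y}\big(|u-U_j(x-X_j+h_j)|+|V-U_j(x-X_j)|\big)\to0.\tag{2.4}$$

It remains to test (1.4) along an arbitrary sequence. After extraction, either $x_k-X_j(t_k)$ is bounded for exactly one $j$, or it tends to infinity in modulus for all $j$. In the first case use (2.4). In the second, $V_\infty$ is constant and $u_\infty=V_\infty$. Each remaining term of the series tends to zero and is bounded by the summable sequence $\beta_j-\alpha_j$. ∎

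Now fix $j$ and omit this index. Passing to the variables $(x-Ct,y-Bt)$ and subtracting a constant from $F$, we arrange that $F(\alpha)=F(\beta)=0$. Then $U'=f(U)$, and the term $iB\cdot\eta$ disappears from (1.3). Put
$$\xi=x-X(t),\qquad a(\xi)=f'(U(\xi)),\qquad\ell=t^{2/5}.$$
For a nondegenerate flux, $\xi a(\xi)<0$ when $|\xi|$ is large. Toward a sonic end $p$, both $|U-p|$ and $|a|$ are of order $1/|\xi|$. Toward a non-sonic end, $|a|$ is of order $1$ and $U-p$ is exponentially small.

The main step toward ii) and iii) is the following.

**Proposition 1.** *For a nondegenerate flux,*
$$\lim_{T\to\infty}\limsup_{t\to\infty}\|h(t)-K_t*h(T)\|_\infty=0.$$

We shall apply (1.5) with a weight that solves the adjoint equation at $U$ and is cut off at distance $\ell$. Three lemmas are needed. In the first two the flux is nondegenerate and $t$ is large.

**Lemma 2.** *We have $|X'|\le A/t$, and for $|\xi|\le c\sqrt t$*
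$$|V-U(\xi)|\le A|\xi|/t,\qquad V_x\le A(1+|\xi|)^{-2}.$$

Fix $L>M/\min_j(\beta_j-\alpha_j)$ and put
$$w_1=(\overline V(t,x-L)-V)_+,\qquad w_2=(V-\underline V(t,x+L))_+,\qquad W=w_1+w_2 .$$
Then $\|W\|_1\le2M$, and $W$ majorizes the function $w$ in (1.5).

**Lemma 3.**

i) *For each $R$, eventually $W=0$ on all the intervals $|x-X_j(t)|\le R$.*

ii) $\|W\|_\infty\le At^{-9/20}$.

iii) $\int^\infty\!\int\Omega W\,dx\,dt<\infty$, *where* $\Omega=\ell^{-1}(\ell^{-1}+|a(\xi)|)e^{-|\xi|/\ell}$.

iv) *Under the shock profile condition, $\|W\|_1\to0$.*

Let $\omega_\delta(y)$ be the probability density proportional to $\exp(-\sqrt{1+\delta^2|y|^2})$, and let $\rho(s,x,y)$ solve
$$\rho_s=\Delta\rho+F'(U(x))\cdot\nabla\rho,\qquad\rho(0,x,y)=\omega_\delta(y).\tag{2.5}$$
Then $\int\rho\,dy=1$. Let $\rho_0$ be the solution with the Dirac mass in place of $\omega_\delta$. Put
$$N(s,x)=\|\nabla\rho(s,x,\cdot)\|_1,\qquad\Gamma_s(y)=\frac1{\beta-\alpha}\int U'(x)\rho_0(s,x,-y)\,dx .$$

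**Lemma 4.** *Statements* i) *and* ii) *hold for every flux.*

i) *For each $\varepsilon>0$ there is $\delta>0$ such that $|\nabla\rho|\le\varepsilon\rho$ for all $s\ge0$.*

ii) *As $s\to\infty$, $\|\Gamma_{s+\tau}(\cdot+y_0)-\Gamma_s\|_1\to0$ for fixed $\tau,y_0$. For fixed $\delta$ and $\bar z\in L^1(\mathbb R)$,*
$$\iint\rho(s,x,y-y_0)z(x,y)\,dx\,dy-\Big(\Gamma_s*\int z\,dx\Big)(y_0)\to0$$
*uniformly in $y_0$ and in $z$ with $|z(x,y)|\le\bar z(x)$.*

iii) *For a nondegenerate flux, $N\le A(1+|x|)s^{-1/2}$ for all $x$, and $N\le A(|a(x)|+s^{-1/2})$ for $|x|\ge A$, with $A$ independent of $\delta$. Moreover $\|\Gamma_s-K_s\|_1\to0$.*

Lemma 4 is proved in Section 3.

**Proof of Lemma 2.** Let $d$ be the distance from $v$ to $\{\alpha,\beta\}$. By nondegeneracy, $f\ge2\kappa d^2$ on $[0,1]$ for some $\kappa>0$. Put $\lambda=2/(\kappa\sqrt t)$ and
$$\Pi=f+\kappa\lambda\Big[4\lambda-\sum_{z=v-\beta,\ \alpha-v}\big(z+\sqrt{\lambda^2+z^2}\big)\Big].$$
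The sum lies between $0$ and $2\lambda+2d$. Therefore
$$\Pi\ge\kappa(\lambda^2+d^2),\qquad(\Pi-f)_{vv}\le-\kappa\lambda^3(\lambda^2+d^2)^{-3/2}.$$
Also $\Pi_\lambda\le8\kappa\lambda$ and $\lambda_t=-\kappa^2\lambda^3/8$. Hence $\Pi^2(\Pi-f)_{vv}\le-\kappa^3\lambda^4\le\Pi_t$, and (2.2) gives $V_x\le f(V)+A/t$.

For $\xi\ge0$ the function $D=V-U$ is nonnegative by Lemma 1. It satisfies $D(0)=0$ and
$$D_\xi\le aD+AD^2+A/t .$$
Since $a\le0$ for large $\xi$, a continuity argument gives $D\le A\xi/t$ for $\xi\le c\sqrt t$. In that range $V_x\le U'+A/t\le A(1+\xi)^{-2}$. The case $\xi\le0$ is symmetric.

Finally, $q=V_x-f(V)$ solves the homogeneous equation (2.1), and $V_t=q_x$. The speed $X'=-V_t/V_x$ is bounded, so $0\le q\le A/t$ in a unit cylinder around $(t,X(t))$. The interior gradient estimate gives $|X'|\le A/t$. ∎

**Proof of Lemma 3.** We may use (2.3) with a constant slightly smaller than $L$. This gives i). Together with the constant case, it also gives $\|W\|_\infty\to0$. In this proof $w$ denotes $w_1$ or $w_2$. By Kato's inequality, with the corresponding sign,
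$$w_t+q_x\le w_{xx},\qquad q=\int_0^wf'(V\pm\sigma)\,d\sigma .\tag{2.6}$$

ii) Multiply (2.6) by $w^{k-1}$, where $k=19$, and integrate by parts:
$$\frac1{k(k-1)}\frac d{dt}\int w^k+\int w^{k-2}w_x^2\le-\int V_x\int_0^w\tau^{k-2}\int_0^\tau f''(V\pm\sigma)\,d\sigma\,d\tau\,dx .$$
By i) and Lemma 1, on the support of $w$ the value $V$ is eventually close to a zero of $P$. So $f''(V\pm\sigma)>0$ there, except in the tails at non-sonic ends.

Consider such a tail, say $\xi>R$ for the shock that ends at $1$. Since $w=0$ at $\xi=R$ and $V\ge U$,
$$\int_{\xi>R}V_xw^k\le\|(w^{k/2})_x\|_2^2\int_R^\infty(\xi-R)V_x\,d\xi\le\|(w^{k/2})_x\|_2^2\int_R^\infty(1-U)\,d\xi .$$
For large $R$ this term is absorbed by the left side. As $\|w\|_1\le M$, the Gagliardo–Nirenberg inequality shows that $Y=\int w^k$ satisfies $Y'\le-cY^{(k+1)/(k-1)}$. Thus $Y\le At^{-9}$. Since $w_x$ is bounded, $\|w\|_\infty^{20}\le AY$.

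iii) Test (2.6) with $b=1-e^{-|\xi|/\ell}$, recalling that $w=0$ near $\xi=0$. For $|\xi|\le c\sqrt t$, Lemma 2 and ii) give $q=(a+o(1/\ell))w$. We also have $X'=o(1/\ell)$, $\ell'>0$, and $\xi a<0$ on the support of $w$. The region $|\xi|>c\sqrt t$ contributes $O(t^{-2})$. Therefore
$$\frac d{dt}\int bw\le-\frac12\int\Omega w+At^{-2},$$
and iii) follows.

iv) For $x\ge X(t)$ put $Z=\int_x^\infty w$. There $f'(V)\le0$ on the support of $w$, so $q\le Aw^2$ and $Z_t\le Z_{xx}+AZ_x^2$. For $\epsilon>0$, the function $Y=(e^{AZ}-1-\epsilon)_+$ is a subsolution of the heat equation. It vanishes for large $x$, and $Y_x=0$ near $X(t)$. In the norm of $L^2(X(t),\infty)$ we have $Y(t,X)^2\le2\|Y\|\|Y_x\|$, whence
$$\frac d{dt}\|Y\|^2+\|Y_x\|^2\le X'^2\|Y\|^2 .$$
By Lemma 2, $\|Y\|$ is bounded and $\|Y_x\|^2$ is integrable in time. So $Y(t,X(t))\to0$ along a sequence. Since $Z(t,X(t))$ is nonincreasing and $\epsilon$ is arbitrary, $Z(t,X(t))\to0$. The left half-line is treated in the same way. ∎

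**Proof of Proposition 1.** Choose a smooth function $0<\zeta_0\le1$ that equals $1$ on $[-1,1]$ and $e^{-|\sigma|}$ for $|\sigma|\ge2$. Put
$$\zeta=\zeta_0(\xi/\ell),\qquad\tilde m(t,y)=\int\zeta\,(u-V)\,dx .$$
We have
$$|u-V|\le V(t,x+L)-V(t,x-L)+w_1(t,x+L)+w_2(t,x-L).\tag{2.7}$$
By Lemmas 2 and 3, the region $|\xi|>R$ contributes at most $A/R+A\ell t^{-9/20}+o(1)$ to $\tilde m$. With (2.4) this yields
$$\|\tilde m(t)-(\beta-\alpha)h(t)\|_\infty\to0.\tag{2.8}$$

Fix a small $\varepsilon$, and take $\delta$ from Lemma 4 i) for $\varepsilon/2$. For $T\le t\le t_0$ put
$$s=t_0-t,\qquad\varrho=\zeta\,\rho(s,\xi,y-y_0).$$
If $T$ is large, then $|\nabla\varrho|\le\varepsilon\varrho$, and (1.5) applies with $M_1=2M$. Here
$$\mathcal R=\zeta\big[(F'(V)-F'(U))\cdot\nabla\rho-X'\rho_\xi\big]+2\zeta_x\rho_\xi+\rho\,(\zeta_t+f'(V)\zeta_x+\zeta_{xx}).$$
The region $|\xi|>c\sqrt t$ contributes at most $At^{-2}$ per unit time to (1.5). In the remaining region Lemma 2 gives
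$$\int|\mathcal R|\,dy\le Ae^{-|\xi|/\ell}\Big[\frac{1+|\xi|}tN+\mathbf 1_{|\xi|\ge\ell}\frac{\ell^{-1}+|a|+N}\ell\Big],\qquad\int|\nabla\varrho|\,dy\le Ae^{-|\xi|/\ell}(N+\ell^{-1}).$$
In the product of $(1+|\xi|)N/t$ with $V_x$, use the first bound of Lemma 4 iii). All other products are supported at large $|\xi|$. There we use the second bound, together with $W+(1+|\xi|)/t\le A/\ell$. After integration in $y$, the integrand in (1.5) is thus at most
$$\frac{Ae^{-|\xi|/\ell}}{t\sqrt s}+A\Big(\Omega+\frac{e^{-|\xi|/\ell}}{\ell\sqrt s}\Big)\big(W+\mathbf 1_{|\xi|\ge\ell}V_x\big).\tag{2.9}$$

The first term integrates to at most $A\int_0^{t_0}t^{-3/5}(t_0-t)^{-1/2}dt\le At_0^{-1/10}$.

The integral of $\Omega W$ over $t\ge T$ tends to zero as $T\to\infty$, by Lemma 3 iii).

The integral of $\Omega V_x$ over $\ell\le|\xi|\le c\sqrt t$ is at most $A\ell^{-3}=At^{-6/5}$. At a sonic end this follows from Lemma 2. At a non-sonic end $p$, the value $V$ lies between $U$ and $p$, so the integral is exponentially small.

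The factor $e^{-|\xi|/\ell}/(\ell\sqrt s)$ is at most $\Omega$ when $s\ge\ell^2$. On the set $s<\ell^2$ we have $t\sim t_0$ and $\int(\ell\sqrt s)^{-1}dt\le A$. This set therefore contributes at most $A\ell(t_0)t_0^{-9/20}+A/\ell(t_0)$, which tends to zero.

At time $t_0$ we have $\iint\varrho(u-V)=(\omega_\delta*\tilde m(t_0))(y_0)$. At time $T$ apply Lemma 4 ii) and iii). We obtain
$$\limsup_{t_0\to\infty}\|\omega_\delta*\tilde m(t_0)-K_{t_0}*\tilde m(T)\|_\infty\le A\varepsilon+o_{T\to\infty}(1),$$
with $A$ independent of $\varepsilon$. Since $h$ is bounded and $\nabla_yh\to0$, we have $\omega_\delta*h-h\to0$ uniformly. Now use (2.8). ∎

**Proof of Theorem 1 ii).** On $L^\infty$ consider the seminorm $\|b\|_*=\lim_{t\to\infty}\|K_t*b\|_\infty$. The limit exists because $K_t$ is a convolution semigroup of probability densities. By Lemma 4, $\|K_s*b-b\|_*=0$ for every $s$.

By Proposition 1 there are bounded functions $b_k=h(T_k)$ with $\limsup_t\|h(t)-K_t*b_k\|_\infty\le2^{-k}$. Choose $s_k$ such that $\|K_{s_k}*(b_{k+1}-b_k)\|_\infty\le2^{1-k}$, and put
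$$m_j=b_1+\sum_{k\ge1}K_{s_k}*(b_{k+1}-b_k).$$
Then $\|m_j-b_k\|_*\le2^{2-k}$ for every $k$, which proves ii). ∎

**Proof of Theorem 1 iii).** Put $m(t,y)=\int(u-V)\,dx$. By Lemma 1, $|V-H(\xi)|\le|U(\xi)-H(\xi)|$. Together with (2.4), (2.7) and Lemma 3 iv), this shows that $m(t)-h(t)\to0$ and $V-U(\xi)\to0$ uniformly. Next,
$$m_t+\operatorname{div}_y\int(g(u)-g(V))\,dx=\Delta_ym,$$
and the inner integral is bounded. By Duhamel's formula, $m(T)-m(0)$ is the divergence of a bounded field. As $\|\nabla K_t\|_1\le At^{-1/2}$, we get $\|m(T)-m(0)\|_*=0$. Proposition 1 now gives $\|h(t)-K_t*m(0)\|_\infty\to0$, and (1.4) completes the proof. ∎

## 3. A priori estimates and solutions defined for all time

We start from an identity, in the setting of Theorem 2 i). Write $q^\sigma$ for $q(t,x+\sigma,y)$, and let $\mathbf e=(1,0,\dots,0)$.

Define $\phi\in[-L,L]$ by requiring $V^\phi$ to be the point of $[V^{-L},V^L]$ nearest to $u$. Put $z=u-V^\phi$, so that $z=0$ where $|\phi|<L$. For a smooth function $\theta(\sigma)$ set
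$$\mu=\varrho V_x,\qquad Q=\mu F'(V)+V_x\nabla\varrho-\varrho V_{xx}\mathbf e,$$
$$E=\int_0^\phi\theta\,\mu^\sigma d\sigma+\theta(\phi)\varrho^\phi z,$$
$$J=\int_0^\phi\theta\,Q^\sigma d\sigma+\theta(\phi)\Big[\varrho^\phi\big(F(u)-F(V^\phi)-\nabla u+(V_x)^\phi\mathbf e\big)+z(\nabla\varrho)^\phi\Big].$$

**Proposition 2.** *Almost everywhere,*
$$\begin{aligned}E_t+\operatorname{div}J={}&-\big(\theta'(\phi)\varrho^\phi+\theta(\phi)(\varrho_x)^\phi\big)(V_x)^\phi|\nabla\phi|^2+\int_0^\phi\theta\,(\mathcal RV_x)^\sigma d\sigma\\&+\theta(\phi)\Big[\mathcal R^\phi z+(\nabla\varrho)^\phi\cdot\big(F(u)-F(V^\phi)-F'(V^\phi)z\big)\Big].\end{aligned}\tag{3.1}$$

**Proof.** The functions $\phi,z,E,J$ are locally Lipschitz. Since $V_{xt}+(f'(V)V_x)_x=V_{xxx}$, we have
$$\mu_t+\operatorname{div}Q=\mathcal RV_x.\tag{3.2}$$

Consider the open set $|\phi|<L$, where $u=V^\phi$. In the next formulas $V,\varrho,\mu,Q$ and their derivatives are evaluated at $x+\phi$. Equation (1.1) becomes
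$$V_x\big(\phi_t+F'(V)\cdot\nabla\phi-\Delta\phi\big)=V_{xx}\big(2\phi_x+|\nabla\phi|^2\big),\tag{3.3}$$
and the last term of $J$ is $-\theta\mu\nabla\phi$. By (3.2), $E_t+\operatorname{div}J$ equals the integral in (3.1) plus
$$\theta\big[\mu\phi_t+(Q-\nabla\mu)\cdot\nabla\phi-\mu\Delta\phi-\mu_x|\nabla\phi|^2\big]-\theta'\mu|\nabla\phi|^2 .$$
Here $Q-\nabla\mu=\mu F'(V)-2\varrho V_{xx}\mathbf e$. By (3.3) the bracket equals $(\varrho V_{xx}-\mu_x)|\nabla\phi|^2=-\varrho_xV_x|\nabla\phi|^2$. This is (3.1).

Almost everywhere on the set $\phi=L$ we may differentiate with $\phi$ held constant. Then (3.1) follows from (3.2) and from $z_t+\operatorname{div}(F(u)-F(V^L))=\Delta z$. The set $\phi=-L$ is treated in the same way. ∎

**Proof of Theorem 2 i).** The field $J$ is bounded by a constant multiple of
$$\varrho\Big(|u-V|+|\nabla(u-V)|+\int_{-L}^L(V_x+|V_{xx}|)^\sigma d\sigma\Big).$$
By interior estimates, $\sup_y|\nabla(u-V)|$ and $V_{xx}$ are integrable in $x$. So $J$ is integrable, and its divergence disappears when (3.1) is integrated.

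Take $\theta=\pm e^{\pm\varepsilon\sigma}$. Then
$$\theta'\varrho+\theta\varrho_x=e^{\pm\varepsilon\sigma}(\varepsilon\varrho\pm\varrho_x)\ge0,$$
so the first term on the right of (3.1) is nonpositive. After a translation in $x$, the other terms are bounded by the integral in (1.5).

Finally, $|\theta(\sigma)\varrho^\sigma\mp\varrho|\le(e^{2\varepsilon L}-1)\varrho$ for $|\sigma|\le L$. Hence $|E\mp\varrho(u-V)|\le A\varepsilon L\varrho|u-V|$. The two choices of sign give the two inequalities in (1.5). ∎

From now on we work with one wave-train. Replacing $u$ by $(u-\alpha)/(\beta-\alpha)$ leaves (1.3) and (2.5) unchanged. We may therefore assume
$$F(0)=F(1)=0,\qquad f>0\ \text{ on }(0,1),\qquad U'=f(U),\qquad a=f'(U).\tag{3.4}$$

**Proof of Lemma 4.** i) Differentiation in $y$ commutes with (2.5), so $|\nabla_y\rho|\le\delta\rho$. Take $r$ and $b$ from Lemma $A_1$, and put $S=r'+ar+r^2$. The function $q=r\rho-\rho_x$ satisfies
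$$q_s-\Delta q-F'(U)\cdot\nabla q-(2r'+a')q=-S'\rho-U'g''(U)\cdot\nabla_y\rho .$$
The right side is nonnegative if $\delta\max_{[0,1]}|g''|\le b$. Since $q(0)\ge0$, we get $\rho_x\le\varepsilon\rho$. The symmetry $(x,u)\mapsto(-x,1-u)$ preserves (3.4) and gives the opposite bound. Replacing $\varepsilon$ by $\varepsilon/2$ and decreasing $\delta$, we obtain i).

ii) We first prove
$$\|\nabla_y\rho(s,x,\cdot)\|_1\le As^{-1/2},\qquad\|\rho_x(s,x,\cdot)\|_1\le As^{-1/2}\,\frac{U(1-U)}{U'}.\tag{3.5}$$
Fix $s_0$. Let $\tilde\rho$ solve (2.5) with $\Delta_y$ replaced by $\frac12\Delta_y$ and with initial value $e^{s_0\Delta_y/2}\omega_\delta$. Then $\tilde\rho(s_0)=\rho(s_0)$, and $\|\nabla_y\tilde\rho(s,x,\cdot)\|_1\le As_0^{-1/2}$ for all $s$. This gives the first bound, also for $\rho_0$.

The function $q=\|\tilde\rho_x(s,x,\cdot)\|_1$ vanishes at $s=0$ and satisfies
$$q_s\le q_{xx}+(aq)_x+As_0^{-1/2}U'.$$
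The function $k=U(1-U)/U'$ satisfies $k''+(ak)'=-2U'$. Comparison gives the second bound.

Integrating the equation for $\rho_0$ against $U'$ gives $\|\partial_s\Gamma_s\|_1+\|\nabla\Gamma_s\|_1\le As^{-1/2}$ for $s\ge1$. This proves the first assertion of ii).

Next, $\int U'(x)\rho(s,x,-y)\,dx=(\omega_\delta*\Gamma_s)(y)$. By (3.5) and dominated convergence, $\|\rho(s,x,-\,\cdot)-\Gamma_s\|_1\to0$ for each $x$. Dominated convergence with the majorant $2\bar z$ gives the second assertion.

iii) The first bound follows from (3.5). For the second, let $|x|$ be large and let $p$ be the corresponding end. Remove the constant drift $g'(p)$ by a change of the variable $y$. The remaining drift is $O(|a(x)|)$ on the backward parabolic cylinder of radius $r_0=c\min(|a(x)|^{-1},\sqrt s)$. The interior estimate bounds $|\nabla\rho|$ by $A/r_0$ times the mean of $\rho$ over this cylinder. Integration in $y$ gives $N\le A/r_0$.

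The last assertion is Lemma $A_2$. ∎

**Proof of Theorem 2 ii).** Assume (3.4), and write $u=U(x+\phi)$ with $\sup|\phi|<L$. Put $m(t,y)=\int(u-U)\,dx$.

*Step 1. The function $m$ has a uniform mean value.* Choose $T_k\to-\infty$ such that $(\Gamma_{-T_k}*m(T_k))(0)$ converges to a number $m_0$. Given $\varepsilon$, take $\delta$ from Lemma 4 i). Apply (1.5) on $[T_k,t_0]$ with $V=U$ and $\varrho=\rho(t_0-t,x,y-y_0)$. Here $\mathcal R=0$ and $w=0$. Letting $k\to\infty$ and using Lemma 4 ii), we obtain
$$|(\omega_\delta*m(t_0))(y_0)-m_0|\le A\varepsilon\qquad\text{for all }t_0,y_0 .\tag{3.6}$$
After translating $U$ and increasing $L$, we may assume $m_0=0$.

*Step 2. The function $\phi$ vanishes.* Fix a solution $\rho$ of (2.5) with $|\nabla\rho|\le\rho/(2L)$. For $t\le0$ use Proposition 2 with $\varrho=\rho(-t)$ and $\theta(\sigma)=\sigma$. The weight $\mu=\varrho U'$ has integral $1$ and satisfies $|\nabla\mu|\le A\mu$. Hence $\mathcal E(t)=\iint E$ is comparable to $\iint\mu\phi^2$, and
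$$\mathcal E'\le-c\iint\mu|\nabla\phi|^2 .$$
Since $\mathcal E$ is bounded, the last integral tends to zero along some sequence $t_k\to-\infty$. Using $|\nabla\mu|\le A\mu$ again, we find that for fixed $x',y'$
$$\iint\mu\,|\phi(x+x',y-y')-\phi(x,y)|\,dx\,dy\to0\quad\text{at the times }t_k.\tag{3.7}$$

For every number $\sigma$ we have $\sigma=\int(U(x+\sigma)-U(x))\,dx$. Taking $\sigma=\phi(x,y)$ gives
$$|(\omega_\delta*m)(y)-\phi(x,y)|\le A\iint\omega_\delta(y')U'(x+x')\,|\phi(x+x',y-y')-\phi(x,y)|\,dx'dy'.$$
Integrate this against $\mu$. By (3.7) the result tends to zero at the times $t_k$. Indeed, the integrand in $(x',y')$ has the integrable majorant $2L\omega_\delta(y')\int U'(x)U'(x+x')\,dx$.

With (3.6) we get $\limsup_k\iint\mu|\phi|\le A\varepsilon$ for every $\varepsilon$. So $\mathcal E(t_k)\to0$. As $\mathcal E$ is nonnegative and nonincreasing, it vanishes for $t\le0$. Hence $\phi\equiv0$. ∎

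## Appendix. The linearized equation

We keep the normalization (3.4).

**Lemma $A_1$.** *For every $\varepsilon>0$ there are $b>0$ and $r\in W^{2,\infty}(\mathbb R)$ such that $0\le r\le\varepsilon$ and $(r'+ar+r^2)'\le-bU'$.*

**Proof.** Let $I=\mathbb R$ if $f'(1)=0$. If $f'(1)<0$, let $I=(-\infty,x_1]$ with $x_1$ large. For small $\kappa>0$ solve
$$r'+ar+r^2=\kappa(2-U),\qquad r(x_0)=0 .$$
For $x>x_0$ we have $r>0$ and $(U'r)'\le2\kappa U'$, so $r\le2\kappa/U'$.

The set $\{x\in I:a\le-\varepsilon/2\}$ is compact, so $r<\varepsilon$ on it when $\kappa$ is small. Elsewhere in $I$, the equality $r=\varepsilon$ would force $r'\le2\kappa-\varepsilon^2/2<0$. Thus $r<\varepsilon$ on $I\cap[x_0,\infty)$. Letting $x_0\to-\infty$, we get a positive solution $r\le\varepsilon$ on $I$. This settles the case $f'(1)=0$.

If $f'(1)<0$, write $r=R(U)$. Then $r'+ar+r^2=(fR)'+R^2$, where the prime on the right denotes $d/dv$. Continue $R$ linearly beyond $v_1=U(x_1)$, with slope $k=R'(v_1)$. For fixed $v_1$ and small $\kappa$, the equation gives
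$$k=O(\kappa),\qquad k\ge\frac{R(v_1)|f'(v_1)|}{2f(v_1)}>0 .$$
Hence $R\le Ak(1-v_1)$ on $[v_1,1]$, with $A$ independent of $v_1$. If $v_1$ is close to $1$ and then $\kappa$ is small, on this interval we have $R\le\varepsilon$ and
$$((fR)'+R^2)'=f''R+2k(f'+R)\le kf'(1)<0 .\qquad∎$$

**Lemma $A_2$.** *For a nondegenerate flux, $\|\Gamma_t-K_t\|_1\to0$ as $t\to\infty$.*

**Proof.** We test the Fourier transform against an approximate eigenfunction, as is done for fractional limits of kinetic equations (cf. [17]).

*Step 1. Reduction.* Put $G=\eta\cdot g$ and $G_*=\eta\cdot g_j$. In the variable $v=U(x)$ we have $\widehat\Gamma_t=e^{-t|\eta|^2}\bar\varphi(t)$, where
$$\varphi_s=(f^2\varphi_v)_v-iG'\varphi,\qquad\varphi(0)=1,\qquad\bar\varphi=\int_0^1\varphi\,dv .$$
Here $|\varphi|\le1$. With $D=\int f^2|\varphi_v|^2dv$ we also have
$$\int_{s_0}^\infty D\,ds\le\|\varphi(s_0)\|_2^2\le1,\qquad\|\varphi-\bar\varphi\|_1\le AD^{1/3}.\tag{A.1}$$
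The first estimate is the energy inequality. For the second, $f\ge cv^2(1-v)^2$ gives $\|\varphi-\varphi(\frac12)\|_1\le A(\tau+\tau^{-1/2}D^{1/2})$ on removing intervals of length $\tau$ at both ends; take $\tau=D^{1/3}$.

For each sonic end $p$ put $\kappa_p=2/f''(p)$ and $\mu_p=(i\eta\cdot\nu_p)^{1/2}$. Then $\widehat K_t=e^{-t|\eta|^2-t\lambda}$, where
$$\lambda=\int_0^1G_*^2/f^2\,dv-\sum_p\kappa_p\mu_p^3 .$$
Both transforms are negligible for $|\eta|>t^{-1/2}\ln t$, so assume the opposite inequality. Write $\lesssim$ for inequality up to a constant times a power of $\ln t$. Let $\mu$ be the largest of $t^{-1/3}$ and the $|\mu_p|$. Then
$$\mu\lesssim t^{-1/4},\qquad|e^{-\lambda s}|\le Ae^{-c\mu^3s}\quad(0\le s\le t).$$
Moreover $|G_*|\le A|\eta|f$ and $\|G-G_*\|_{C^2}\le A\mu^2$.

*Step 2. The test function.* Let $\chi(\frac12)=0$, with $\chi'=G_*/f^2$ on $[1/t,1-1/t]$ and $\chi'=0$ elsewhere. Then $\|\chi\|_1\lesssim t^{-1/2}$ and $|G_*'\chi|\lesssim t^{-1}$. For each sonic end put
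$$d_p=|v-p|,\qquad z_p=\kappa_p\mu_p/d_p,\qquad\Psi_p=(1+z_p)e^{-z_p}-1,\qquad N_p=\mu_p^2(p-v)(1-e^{-z_p}).$$
Direct calculation gives $|\Psi_p|\le A\min(1,\mu^2/d_p^2)$ and
$$N_p'=\mu_p^2\Psi_p,\qquad\kappa_p^{-2}d_p^4\Psi_p'=N_p-\mu_p^2(p-v)=O(\mu^2d_p).$$
Define
$$\Phi=1+i\chi+\sum_p\Psi_p,\qquad\mathcal M=iG+\sum_p(1-d_p)^2N_p .$$
Then $\|\Phi-1\|_1\lesssim\mu$ and $\mathcal M(0)=\mathcal M(1)=0$. So $Z=\int\varphi\Phi\,dv$ satisfies
$$Z'=\int(\mathcal M-f^2\Phi')\varphi_v\,dv+\int(\mathcal M'-iG'\Phi)\varphi\,dv .\tag{A.2}$$

For the first integral write
$$\begin{aligned}\mathcal M-f^2\Phi'={}&i(G_*-f^2\chi')+\Big[i(G-G_*)+\sum_p(1-d_p)^2\mu_p^2(p-v)\Big]\\&+\sum_p\big((1-d_p)^2\kappa_p^{-2}d_p^4-f^2\big)\Psi_p'.\end{aligned}$$
The square bracket has $C^2$ norm $O(\mu^2)$. It vanishes at $0$ and $1$, and to second order at sonic ends, so it is $O(\mu^2f)$. The last sum is also $O(\mu^2f)$, since its coefficients are $O(d_p^5(1-d_p)^2)$. Therefore $\|(\mathcal M-f^2\Phi')/f\|_2\lesssim\mu^2$.

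For the second integral write
$$\mathcal M'-iG'\Phi=G'\chi+\sum_p\Big[\big((1-d_p)^2\mu_p^2-iG'\big)\Psi_p+2(1-d_p)\kappa_p\mu_p^3\,\frac{1-e^{-z_p}}{z_p}\Big].$$
The coefficient of $\Psi_p$ is $O(|\eta|d_p)$. Up to an error of $L^1$ norm $\lesssim t^{-1/2}\mu^2$, this expression therefore equals
$$q=G_*'\chi+\sum_p2(1-d_p)\kappa_p\mu_p^3 .$$
We have $|q|\lesssim\mu^3$ and $\int q\,dv=-\lambda+O(|\eta|^2/t)$.

From (A.1) and (A.2) we conclude that
$$|Z'+\lambda Z|\lesssim\mu^2D^{1/2}+\mu^3D^{1/3}+t^{-1/2}\mu^2 .$$
Integration and Hölder's inequality give, for $0\le s_0\le s\le t$,
$$|\bar\varphi(s)-e^{-\lambda(s-s_0)}\bar\varphi(s_0)|\lesssim\mu^{1/2}\|\varphi(s_0)\|_2+\mu+t^{-1/2}/\mu .\tag{A.3}$$

*Step 3. Conclusion.* Taking $s_0=0$ in (A.3), we get $|\bar\varphi(s)-e^{-\lambda s}|\lesssim t^{-1/8}$.

If $\mu\ge t^{-3/10}$, this can be improved. Choose $s_0\in[t/4,t/2]$ with $D(s_0)\le4/t$. The exponential is then negligible, and by (A.1), $\|\varphi(s_0)\|_2^2\le\|\varphi(s_0)\|_1\lesssim t^{-1/8}$. A second use of (A.3) gives $|\bar\varphi(t)-e^{-\lambda t}|\lesssim t^{-3/16}$.

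Let $k\le2$ be the dimension of the span of the $\nu_p$. Within our range of frequencies, the set $\mu\le t^{-3/10}$ has measure $\lesssim t^{-(n-k)/2-3k/5}$. Plancherel's theorem yields
$$t^{(n-k)/2+2k/3}\,\|\Gamma_t-K_t\|_2^2\lesssim t^{-1/4+k/15}+t^{-3/8+k/6}\to0 .$$
For every $\epsilon>0$, the density $K_t$ has mass at least $1-\epsilon$ in a box of volume $A_\epsilon t^{(n-k)/2+2k/3}$. By the Cauchy–Schwarz inequality, $\Gamma_t-K_t\to0$ in $L^1$ of this box. Since both functions are probability densities, the lemma follows. ∎
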